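\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newcommand{\placeholder}{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ann}{ann}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}

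\title[Nearly exponential rank bounds]{Nearly Exponential Rank Bounds for Differential Modules and Matrix Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a regular local ring of dimension $n$ and characteristic $p>0$, we prove that every free differential module with nonzero homology of finite length has rank at least $\exp(n^{1-o(1)}/p^2)$. No flag or grading is assumed. The same bound follows for the size of every reduced matrix factorization of an isolated hypersurface singularity, whatever its degree or multiplicity. In each positive characteristic this gives the growth predicted for matrix factorizations by Buchweitz--Greuel--Schreyer, up to the term $o(1)$. The proof compares the homology of tensor powers along a tower of generic slices.
\end{abstract}

\maketitle

\section{Introduction}

A free differential module over a ring $R$ amounts to a square matrix $\partial$ with $\partial^2=0$. The rank conjectures of commutative algebra predict that if $R$ is regular local of dimension $n$, and the homology of $\partial$ is nonzero of finite length, then the size of the matrix is exponential in $n$. How much is known depends on the additional structure that the matrix carries.

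For free resolutions, Walker \cite{Wal} proved the bound $2^n$ outside characteristic $2$. Avramov--Buchweitz--Iyengar \cite{ABI} conjectured the same bound for free flags, that is, for strictly block triangular matrices. Iyengar--Walker \cite{IW} disproved this outside characteristic $2$, and asked whether some exponential bound still holds for complexes. VandeBogert \cite{Van} recently proved the conjecture for flags in characteristic $2$.

Minimal free resolutions of differential modules need not be flags \cite{BE}. Banks--VandeBogert \cite{BV} describe them by deforming the resolution of the homology. They study the loss of rank caused by unit entries in the deformation, which they call Betti deficiency. The theorems above do not limit this loss.

\begin{question}\label{q:main}
How small can an arbitrary free differential module with nonzero homology of finite length be?
\end{question}

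A lower bound here applies to matrix factorizations, since their endomorphism complexes are free differential modules. Buchweitz--Greuel--Schreyer \cite{BGS} conjectured a lower bound on the ranks of maximal Cohen--Macaulay modules over hypersurfaces. It implies that a reduced matrix factorization of an isolated singularity in $n$ variables has size at least $2^{\lfloor (n-1)/2\rfloor}$; see \cite{Erm,BW}. This is known for quadrics and simple singularities \cite{Kno}, in some cases of low rank \cite{Tri}, and for generic forms of given degree and strength \cite{Erm}. There are also exponential bounds under symmetry hypotheses \cite{Pol}, and recent bounds for Ulrich bundles \cite{LRT,Kth}. We know of no published bound for arbitrary factorizations that is better than polynomial in $n$.

The obstacle is already visible in two variables. Write $h(-)$ for the length of the homology.

\begin{example}\label{ex:two}
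Over $\Bbbk[[x,y]]$, the matrix
\[
\partial=\begin{pmatrix} xy&-x^2\\ y^2&-xy\end{pmatrix}
\]
defines a differential module $D$ with homology $\Bbbk$ and no free flag \cite[Example 5.8]{BE}. It is what remains of the Koszul complex after one adds a unit map from the last term to the first and cancels that unit. In characteristic $2$ one finds $h(D\otimes D)=4$, whereas $\rank(D)\,h(D)=2$. So the inequality
\begin{equation}\label{eq:flag}
h(X\otimes G)\le \rank(G)\,h(X),
\end{equation}
which holds when $G$ is a flag and is used in both \cite{Wal} and \cite{Van}, fails in general. External tensor powers of $D$ have rank $2^{n/2}$ in $n$ variables, and violate \eqref{eq:flag} by a factor of $2^{n/2}$.
\end{example}

\subsection{Example: Replacing the flag by an annihilator}
Let $P$ be a $\mathbb Z/2$-graded free complex of rank $N$ with $0<h(P)<\infty$, and put $B=\End(P)$. In characteristic $p$, a Tate construction gives $k^nh(B)\le h(B^{\otimes k})$ for every power $k$ of $p$. Let $I$ be the ideal of elements that are null-homotopic on $P$. Estimating both sides in terms of $I$ yields
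\[
k^n\,\ell(R/I)\le k^nh(B)\le h(B^{\otimes k})\le N^{2k}\,e(I).
\]
If $I$ is a parameter ideal, its colength equals its multiplicity, and $N$ is exponentially large. If $I$ is a high power of the maximal ideal, the two differ by nearly $n!$. One must then take $k$ comparable to $n$, and learns nothing about $N$.

We avoid this loss by working in two different dimensions. On a generic slice of dimension $j$, we bound the homology of $B^{\otimes k}$ in terms of the homology of $B$ in dimension $Aj$. The factorial loss is then only $j!$, and a saving of $2^{Aj}$ absorbs it once $A\ge\log_2 n$.

The outcome is a growth estimate. If $N$ is small, a normalized $j$th root of the length of $H(B)$ on a $j$-dimensional slice increases by a large factor whenever $j$ is multiplied by $A$. For a well chosen system of parameters, however, this quantity varies by at most a polynomial factor over all dimensions. Hence $N$ cannot be small.

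\subsection{Results}
For $n\ge3$, put
\[
\Theta(n)=n\exp\!\big(-C\sqrt{\log n\,\log\log n}\,\big)=n^{1-o(1)},
\]
where $C$ is an absolute constant that will be fixed in Theorem \ref{thm:periodic}.

\begin{theorem}\label{thm:dm}
Let $R$ be a regular local ring of characteristic $p>0$ and dimension $n\ge3$. If $D$ is a finite free differential $R$-module whose homology is nonzero of finite length, then
\[
\rank D\ge 2^{\Theta(n)/p^2}.
\]
\end{theorem}

The Koszul complex has rank $2^n$. In each positive characteristic, the answer to Question \ref{q:main} is therefore $\exp(n^{1-o(1)})$.

\begin{theorem}\label{thm:mf}
Let $(R,\fm)$ be a regular local ring of characteristic $p>0$, and let $0\ne f\in\fm^2$. Suppose that the singular locus of $R/f$ has codimension $c\ge3$ in $\operatorname{Spec}R$. If $\phi,\psi$ are $s\times s$ matrices with entries in $\fm$, with $s\geq 1$ and $\phi\psi=f\cdot\id$, then
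\[
s\ge2^{\Theta(c)/p^2}.
\]
\end{theorem}

The bound does not involve the degree, multiplicity or Milnor number of $f$. It falls short of the conjecture of \cite{BGS} in three ways. It is not quite exponential, it says nothing in characteristic zero, and passing from matrix size to module rank costs a factor of the multiplicity.

Section \ref{sec:background} sets up periodic complexes and extends the length inequality of \cite{Van} to the form we need. Section \ref{sec:main} proves the estimates on generic slices and deduces the main result, Theorem \ref{thm:periodic}. Section \ref{sec:apps} applies it to Betti numbers, matrix factorizations and vector bundles.

\section{Periodic complexes}\label{sec:background}

Rings are commutative and Noetherian. We write $\ell$ for length, $e$ for multiplicity, $\overline I$ for integral closure, and $K(\underline a)$ for a Koszul complex.

\begin{definition}
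A \emph{periodic complex} is a $\mathbb Z/2$-graded finite free module $X$ with an odd endomorphism $\partial$ such that $\partial^2=0$. Its \emph{rank} is its total rank, and $h(X)$ is the total length of its homology. The ideal $\ann(X)$ consists of the elements $a$ for which $a\cdot\id_X$ is null-homotopic.

In characteristic $p$, and for a power $q$ of $p$, the complex $X^{[q]}$ is obtained by raising the entries of $\partial$ to the $q$th power.
\end{definition}

Tensor products, shifts, cones and $\End(X)=X\otimes X^*$ carry the usual signs. We also form $X\otimes G$ when $G$ is a bounded complex of arbitrary modules. The ideal $\ann(X)$ is the annihilator of the class of $\id$ in $H(\End X)$.

\begin{lemma}\label{lem:basic}
Let $X$ be a periodic complex over a local ring $R$.
\begin{enumerate}
\item If $G$ is a bounded complex of modules, then $h(X\otimes G)\le\sum_ih(X\otimes G_i)$. The functor $X\otimes-$ preserves quasi-isomorphisms between such complexes.
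\item Suppose that $R$ is Cohen--Macaulay, $a_1,\dots,a_j$ is a system of parameters, and $h(X)<\infty$. Put $X_i=X\otimes K(a_1,\dots,a_i)$. If $\ell(a_{i+1}H(X_i))\le\lambda\rank X_i$ for $0\le i<j$, then
\[
h(X)\le\rank(X)\big(j\lambda+2^{-j}\ell(R/\underline a)\big).
\]
\item Suppose that $R$ is regular. If $X$ is acyclic, it is contractible. In general, $X$ is obtained up to homotopy from $R$ and $R[1]$ by finitely many cones.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the inequality, filter $G$ by degree. For the second statement, note that a bounded acyclic complex has a finite filtration with contractible quotients, and that $X\otimes-$ is exact.

(2) The long exact sequence of a cone gives $h(X_{i+1})=2h(X_i)-2\ell(a_{i+1}H(X_i))$. Thus
\[
2^{-i}h(X_i)\le2^{-i-1}h(X_{i+1})+\lambda\rank X.
\]
Sum these inequalities, and use $h(X_j)=h(X/\underline aX)\le\rank(X)\,\ell(R/\underline a)$.

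(3) The cycles of an acyclic $X$ are arbitrarily high syzygies. Hence they are free, and $X$ splits. In general, choose a map $F\to X$ that is surjective on homology, where $F$ is free with zero differential. The homology of its cone is a first syzygy of $H(X)$. Induct on the projective dimension of $H(X)$, choosing the map to be a quasi-isomorphism when $H(X)$ is free.
\end{proof}

In particular, suppose $R$ is regular and $0<h(X)<\infty$. Then $X$ is contractible at every nonmaximal prime, so $\ann(X)$ is $\fm$-primary. All tensor powers of $X$ and of $\End(X)$ then have homology of finite length.

For $p=2$, flags $X$, and no elements $y_i$, the next inequality is due to VandeBogert \cite{Van}, and we follow his strategy. A topological counterpart for odd $p$, joint with Walker, is announced in the same paper. The exactness property in the proof is the chain-level form of \cite[Proposition III.1.1]{NS}.

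\begin{proposition}\label{prop:tate}
Let $R$ be regular local of characteristic $p$ and dimension $n$, and let $y_1,\dots,y_{n-j}$ be part of a system of parameters. If $X$ is a periodic complex with $h(X)<\infty$ and $k$ is a power of $p$, then
\[
k^j\,h(X/\underline yX)\le h(X^{\otimes k}/\underline yX^{\otimes k}).
\]
\end{proposition}

\begin{proof}
By iteration we may assume $k=p$. Let $\sigma$ be the signed cyclic permutation of $X^{\otimes p}$, let $\nu=1+\sigma+\dots+\sigma^{p-1}$, and let $u$ be a variable. Over $R[u]$, define $T(X)=X^{\otimes p}\oplus X^{\otimes p}[1]$ with differential
\[
(z,z')\longmapsto\big(\partial z+u\nu z',\ -\partial z'+u(1-\sigma)z\big).
\]
The same formula applies to any periodic complex with an action of $C_p=\langle\sigma\rangle$. We first work over the regular local ring $R'=R[u]_{\fm R[u]}$, in which $u$ is a unit. Extending scalars from $R$ to $R'$ preserves lengths.

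Fix a bounded finite free complex $G$, and put $\Psi(X)=H(T(X)\otimes G)$. Consider an exact sequence $0\to X'\to X\to X''\to0$ of periodic complexes. It gives a $C_p$-stable filtration of $X^{\otimes p}$ whose outer quotients are $X'^{\otimes p}$ and $X''^{\otimes p}$. Since $p$ is prime, the other quotients have the form $Z\otimes R'[C_p]$. They contribute contractible complexes, because the periodic complex on $R'[C_p]$ with maps $1-\sigma$ and $\nu$ is contractible over $R'$. Thus $\Psi(X')\to\Psi(X)\to\Psi(X'')$ is exact. In particular, $\Psi$ is additive.

If $X$ is the cone of $\id_{R'}$, or its shift, then $X^{\otimes p}$ comes from a bounded acyclic complex of $R'[C_p]$-modules. Such a complex is filtered by equivariantly contractible ones, so $\Psi(X)=0$. Hence $\Psi$ vanishes on all contractible complexes. It is therefore homotopy invariant, and it takes cone sequences to long exact sequences.

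Moreover, $\Psi(a\cdot\id)=a^p$. Since $\sigma$ acts trivially on $R'[1]^{\otimes p}$, we also have $\Psi(X[1])\cong\Psi(X)$ as ungraded modules. It follows that $\Psi(X\otimes K(a))$ and $H(T(X)\otimes K(a^p)\otimes G)$ are both extensions of the kernel of $a^p$ on $\Psi(X)$ by its cokernel. Applying this to each $y_i$ in turn gives
\begin{equation}\label{eq:TK}
h\big(T(X\otimes K(\underline y))\big)=h\big(T(X)\otimes K(\underline y^p)\big).
\end{equation}

Now take $G=R'$. Then $\Psi(R'[i])\cong R'^2$ for $i=0,1$. Viewing a homology class as a homotopy class of maps $z\colon R'[i]\to X$, we obtain a natural map
\[
\bigoplus_{i=0,1}H_i(X)\otimes_{R',\mathrm{Frob}}\Psi(R'[i])\longrightarrow\Psi(X),\qquad z\otimes w\longmapsto\Psi(z)(w).
\]
Frobenius is flat by Kunz's theorem, so the source also takes cone sequences to long exact sequences. The map is bijective for $R'$ and $R'[1]$. By Lemma \ref{lem:basic}(3) and the five lemma, it is bijective for all $X$. Frobenius pullback multiplies length by $p^n$, so the left side of \eqref{eq:TK} equals $2p^nh(X/\underline yX)$.

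Finally, let $H$ be the homology of $T(X)\otimes K(\underline y^p)$ over $R[u]_{(\fm,u)}$. The module $H/uH$ embeds in the homology at $u=0$, which has finite length $2h(X^{\otimes p}\otimes R/\underline y^p)$. Thus $\dim H\le1$. If $H\otimes R'\neq0$, the associativity formula gives $\ell(H\otimes R')\le e(u;H)\le\ell(H/uH)$. Since $R/\underline y^p$ is filtered by $p^{n-j}$ copies of $R/\underline y$, we conclude that
\[
2p^nh(X/\underline yX)\le2p^{n-j}h(X^{\otimes p}/\underline yX^{\otimes p}).\qedhere
\]
\end{proof}

We end this section with three classical facts. Let $R$ be regular local of dimension $n\ge2$ with infinite residue field, and let $I$ and $\fa$ be $\fm$-primary ideals.
\begin{enumerate}
\item[(M1)] One has $e(I)\le n!\,\ell(R/I)$ \cite{Lec}.
\item[(M2)] One has $\overline{I^{w+n}}\subseteq I^w$ for all $w\ge0$ \cite{LS}.
\item[(M3)] There are mixed multiplicities $e_i(\fa|I)$ such that $e(I^a\fa^b)=\sum_i\binom nia^{n-i}b^ie_i(\fa|I)$. They do not increase when either ideal is enlarged, and they do not change when $I$ is replaced by a reduction. If $\underline y$ consists of $n-1$ general elements of a reduction of $I$, then $e_1(\fa|I)=e(\fa;R/\underline y)$. Consequently $e(I;R/g)\ge e_1(\fa|I)$ for every nonzero $g\in\fa$. See \cite[Chapter 17]{HS}.
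\end{enumerate}

\section{Bounding the Rank of a Periodic Complex}\label{sec:main}

\subsection{Building generic slices}

\begin{construction}\label{con:slice}
Let $S=\Bbbk[[x_1,\dots,x_m]]$ with $\operatorname{char}\Bbbk=p$. Let $1\le j<m$ and $r=m-j$. Take indeterminates $c_{ba}$ for $1\le b\le r$ and $1\le a\le j$, and let $\mathbb K$ be an algebraic closure of $\Bbbk(c)$. The \emph{generic $j$-dimensional slice} of $S$ is the $S$-algebra
\[
S'=\mathbb K[[x_1,\dots,x_j]],\qquad x_{j+b}\longmapsto\sum_{a\le j}c_{ba}x_a.
\]
A nonzero form over $\Bbbk$ does not vanish on a generic subspace, so $S\to S'$ is injective.
\end{construction}

Fix a power $q$ of $p$. Put $z_a=x_a^q$ and $\fz=(z_1,\dots,z_j)$. We will show that few homology classes on a slice can be represented by cycles with coefficients in $\fz^r$. For this we need an explicit resolution of $\fz^r$, the complex of boxes of Nagel--Reiner \cite{NR}.

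Let $\Sigma$ be the set of tuples $\sigma=(\sigma_1,\dots,\sigma_r)$ of nonempty subsets of $\{1,\dots,j\}$ such that $\max\sigma_b\le\min\sigma_{b+1}$. These are the cells of a subcomplex of a product of $r$ simplices. Put $z_\sigma=\prod_b\prod_{a\in\sigma_b}z_a$. For a power series ring $O$ in $x_1,\dots,x_j$ over a field, let $J=\bigoplus_{\sigma\in\Sigma}z_\sigma O$. Its differential is the cellular boundary, with each incidence number multiplying the corresponding inclusion of ideals.

\begin{lemma}\label{lem:boxes}
The complex $J$ is a free resolution of $\fz^r$, and $|\Sigma|\le2^{m+j}$.
\end{lemma}

\begin{proof}
There are $\binom{m-1}{r}$ choices for the maxima $a_b=\max\sigma_b$. Once they are fixed, the other elements of $\sigma_b$ lie in $[a_{b-1},a_b)$, where $a_0=1$. These intervals are disjoint, which gives the count.

Write $J(j,r)$ for $J$, with $J(j,0)=O$ and $J(0,r)=0$ for $r>0$. Put $\fz'=(z_1,\dots,z_{j-1})$. The cells with $j\notin\sigma_r$ or $\sigma_r=\{j\}$ span a subcomplex $J(j-1,r)\oplus z_jJ(j,r-1)$. The quotient is a shift of $z_jJ(j-1,r)$. By induction, the connecting map is, up to sign, the injection in the exact sequence
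\[
0\to z_j\fz'^r\to\fz'^r\oplus z_j\fz^{r-1}\to\fz^r\to0.\qedhere
\]
\end{proof}

The next lemma is our main new estimate. It plays the role for homology that Green's hyperplane restriction theorem \cite{Gre} plays for Hilbert functions. Note that the bound does not involve the rank of $X$.

\begin{lemma}\label{lem:tail}
In Construction \ref{con:slice}, let $X$ be a periodic complex over $S$ with $h(X)<\infty$, and put $X'=X\otimes_SS'$. Then the image of $H(\fz^rX')\to H(X')$ has length at most
\[
4^m\,h(X)/q^r.
\]
\end{lemma}

\begin{proof}
Call this length $\tau$. By flatness we may compute it with $O=\Bbbk(c)[[x_1,\dots,x_j]]$ in place of $S'$. Put $y_b=x_{j+b}-\sum_ac_{ba}x_a$, and consider the $S$-algebras
\[
V=O[y_1,\dots,y_r]/(y_b^q)\quad\text{and}\quad E=O[\eps_{ba}]/(\eps_{ba}^q).
\]
Here $E$ is a $V$-algebra through $y_b\mapsto\sum_a\eps_{ba}x_a$, which is well defined because $q$ is a power of $p$. Thus $V$ is a thickening of the slice, and $E$ is an infinitesimal family of slices inside it.

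The $c_{ba}$ are algebraically independent, so the substitution $c\mapsto c+\eps$ on coefficients defines a ring map $O\to E$. It makes $E$ a free $O$-module of rank $q^{jr}$, and its composite with $S\to O$ is the structure map $S\to E$. Hence
\begin{equation}\label{eq:family}
\text{the image of } H(X\otimes\fz^rE)\to H(X\otimes E)\text{ has length }q^{jr}\tau.
\end{equation}
From now on $E$ has its original $O$-algebra structure. We will factor the map in \eqref{eq:family} through a small complex of free $V$-modules.

Write $E=\bigotimes_bE^b$ and $V=\bigotimes_bV^b$ over $O$, where $E^b$ involves $\eps_{b1},\dots,\eps_{bj}$ and $V^b$ involves $y_b$. Let $E^b_a\subseteq E^b$ be the $O$-subalgebra generated by $y_b$ and the $\eps_{ba'}$ with $a'\ne a$. It contains $x_a\eps_{ba}$, so
\[
z_aE^b\subseteq E^b_a.
\]
It therefore has rank $q^j$ over $O$, and it is spanned by $q^j$ monomials in its generators. These monomials must be a basis. So $E^b_a$ is free of rank $q^{j-1}$ over $V^b$.

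For a nonempty set $\alpha\subseteq\{1,\dots,j\}$ with least element $a$, put $z_\alpha=\prod_{i\in\alpha}z_i$ and $E^b_\alpha=z_{\alpha\setminus a}E^b_a$. Then
\[
z_\alpha E^b\subseteq E^b_\alpha\subseteq E^b_{\alpha'}\qquad\text{whenever }\emptyset\ne\alpha'\subseteq\alpha.
\]
The first inclusion follows from the previous display. The second is clear if $a\in\alpha'$. If $a\notin\alpha'$, then $E^b_\alpha\subseteq z_{\alpha'}E^b\subseteq E^b_{\alpha'}$.

For $\sigma\in\Sigma$, put $E_\sigma=\bigotimes_bE^b_{\sigma_b}\subseteq E$. This is a free $V$-module of rank $q^{(j-1)r}$. It contains $z_\sigma E$, and it is contained in $E_{\sigma'}$ for every face $\sigma'$ of $\sigma$. The cellular boundary therefore makes $W=\bigoplus_\sigma E_\sigma$ a complex, and the augmentation of $J\otimes_OE$ factors as
\[
J\otimes_OE=\bigoplus_\sigma z_\sigma E\ \subseteq\ W\longrightarrow E.
\]
The complex $J\otimes_OE$ resolves $\fz^rE$, so the map in \eqref{eq:family} factors through $H(X\otimes W)$. The Koszul resolution of $V$ gives $h(X\otimes V)\le2^rh(X)$. By Lemmas \ref{lem:basic}(1) and \ref{lem:boxes},
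\[
q^{jr}\tau\le h(X\otimes W)\le2^{m+j}\,q^{(j-1)r}\,2^r\,h(X).\qedhere
\]
\end{proof}

\subsection{Choosing the parameters}

\begin{notation}
Until Theorem \ref{thm:periodic}, let $R=\Bbbk[[t_1,\dots,t_n]]$, where $n\ge2$ and $\Bbbk$ is algebraically closed of characteristic $p$. Let $P$ be a periodic complex of rank $N$ with $0<h(P)<\infty$, whose differential $\partial$ has entries in $\fm$.

The matrix $\partial$ has rank $\rho=N/2$ at every nonmaximal prime. Writing $I_i(\partial)$ for its ideals of minors, we define the $\fm$-primary ideals
\[
\fa=\fm I_\rho(\partial),\qquad\fb=\fm I_{\rho-1}(\partial),\qquad I(s)=\big(\overline{\fa^s}:\fb^s\big)\quad(s\ge1).
\]
\end{notation}

Thus $g\in I(s)$ exactly when $v(g)\ge s(v(\fa)-v(\fb))$ for every Rees valuation $v$ of $\fa$. Choose $M$ with $\fm^M\subseteq\fa$. Since $\fa\subseteq\fm\fb$, we have
\begin{equation}\label{eq:sandwich}
\fm^{Ms}\subseteq I(s)\subseteq\fm^s.
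\end{equation}

On a curve, $v(\fa)-v(\fb)$ is the order of the largest invariant factor of $\partial$. We want parameters that are divisible by this factor on every curve, but are not much deeper than it on a generic curve. The following lemma supplies them, after a Frobenius pullback. It is a local analogue of the orthogonality estimate of \cite{BDPP}.

\begin{lemma}\label{lem:position}
There is a power $s$ of $p$ such that $I=I(s)$ satisfies
\[
s\big(e_1(\fa|I)-e_1(\fb|I)\big)\ge e(I)/2.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the infimum of $e(I(s))/s^n$ over all powers $s$ of $p$. By \eqref{eq:sandwich}, $\mu\ge1$. Let $\eta<1$ be the reciprocal of a power of $p$, and choose $s$ so that $I=I(s)$ has $e(I)\le(1+\eta^2)\mu s^n$. Suppose that the asserted inequality fails for this $s$. We will obtain a contradiction when $\eta$ is small.

Choose $g_1\in I$ and $g_2\in\fb$ with $v(g_1)=v(I)$ and $v(g_2)=v(\fb)$ for all Rees valuations $v$ of $\fa$ and of $I$. Put $g=g_1g_2^s$. For a large power $w$ of $p$, put $\fc=I^w\fa^{s\eta w}$. If $0\le i\le\eta w$ and $f\in(\fc:g^i)$, then each of these valuations satisfies
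\[
v(f)\ge(1-\eta)w\,v(I)+s\eta w\big(v(\fa)-v(\fb)\big).
\]
The Rees valuations of $\fa$ show that $(\fc:g^i)\subseteq I(sw)$. Those of $I$, together with (M2), show that $(\fc:g^i)\subseteq I^{(1-\eta)w-n}$. Now use the exact sequences
\[
0\to R/(\fc:g^{i+1})\xrightarrow{\ g\ }R/(\fc:g^i)\to R/\big((\fc:g^i)+gR\big)\to0
\]
for $0\le i<\eta w$. With (M1), they give
\[
\frac{\mu(sw)^n}{n!}\le\ell\big(R/I(sw)\big)\le\ell(R/\fc)-\eta w\,\ell\big(R/(I^{(1-\eta)w-n}+gR)\big).
\]

Multiply by $n!/w^n$ and let $w\to\infty$. By additivity and (M3), we have $e(I;R/g)\ge e(I)+s\,e_1(\fb|I)$. Hence
\[
\mu s^n\le\sum_i\binom ni(s\eta)^ie_i(\fa|I)-n\eta(1-\eta)^{n-1}\big(e(I)+s\,e_1(\fb|I)\big).
\]
By \eqref{eq:sandwich}, the numbers $s^ie_i(\fa|I)$ and $s\,e_1(\fb|I)$ are at most $(Ms)^n$. So for some $C_1$ depending only on $n$ and $M$,
\[
\mu s^n\le e(I)+n\eta\big(s\,e_1(\fa|I)-s\,e_1(\fb|I)-e(I)\big)+C_1\eta^2s^n
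\le e(I)-\tfrac12n\eta\,e(I)+C_1\eta^2s^n.
\]
Since $\mu s^n\le e(I)\le(1+\eta^2)\mu s^n$, this gives $n\mu/2\le(\mu+C_1)\eta$. That is false for small $\eta$.
\end{proof}

\begin{construction}\label{con:param}
Fix $s$ and $I$ as in Lemma \ref{lem:position}, and let $x_1,\dots,x_n$ generate a reduction of $I$. Replace each $x_i$ by $x_i+\gamma t_it_1^{pMs}$ for a general $\gamma\in\Bbbk$. The added terms lie in $\fm I$, so we still have a reduction. They add $\gamma t_1^{pMs}\id$ to the Jacobian matrix, so its determinant is now nonzero. Thus $R$ is free of rank $d:=e(I)$ over $S=\Bbbk[[x_1,\dots,x_n]]$, and its discriminant $\Delta\in S$ is nonzero.

A \emph{slice of $R$} is a ring $R'=R\otimes_SS'$, where $S'=\mathbb K[[x_1,\dots,x_j]]$ is obtained from $S$ by applying Construction \ref{con:slice} finitely many times. It is the quotient of $\mathbb K[[t_1,\dots,t_n]]$ by $n-j$ independent linear forms in the $x_i$. Since $\Delta$ remains nonzero in $S'$, the ring $R'$ is reduced and generically \'etale over $S'$.

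For a power $\delta$ of $p$, put $B=\End(P^{[s\delta]})$. The \emph{scale} of a slice $R'$ of dimension $j$ is
\[
g(R')=\big(h(B\otimes R')/d\big)^{1/j}.
\]
The slices do not depend on $\delta$. We will fix finitely many of them and then take $\delta$ large. Constants implied by $O(-)$ may depend on everything except $\delta$.
\end{construction}

\begin{lemma}\label{lem:ann}
With this notation:
\begin{enumerate}
\item each $x_i^{n\delta}$ lies in $\ann(P^{[s\delta]})$;
\item on a slice $R'$ of dimension $1$, the submodule $R'\cdot\id$ of $H(B\otimes R')$ has length at least $d\delta/2-O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a local domain over $R$ in which the ideals $I_1(\partial),\dots,I_\rho(\partial)$ become principal and nonzero. There, row and column operations diagonalize $\partial$, with nonzero entries $\gamma_1\mid\dots\mid\gamma_\rho$. The kernel of $\partial$ is a free summand of rank $\rho$ that contains the image. The induced map from a complement to the kernel is a square matrix with invariant factors $\gamma_i$. So the homology is the direct sum of the cyclic modules defined by the $\gamma_i$. Also, $\gamma_\rho$ times the inverse of this square matrix gives a null-homotopy for $\gamma_\rho$, after taking its odd part.

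(1) The argument is of Brian\c con--Skoda type. Applying Frobenius to a homotopy reduces us to $\delta=1$. Let $Y$ be the normalized blowup of $\fm\prod_{i\le\rho}I_i(\partial)$. Locally on $Y$ we have $\fa\mathcal O_Y=\gamma_\rho\fb\mathcal O_Y$, so $x_i\in I(s)$ is divisible by $\gamma_\rho^s$. Hence $x_i$ is locally null-homotopic on $P^{[s]}\otimes\mathcal O_Y$, and it kills the homology sheaves $\mathcal H$ of $B\otimes\mathcal O_Y$.

Let $\check C$ be a finite affine \v Cech complex of $\mathcal O_Y$. The \v Cech filtration gives a convergent spectral sequence from $H^a(Y,\mathcal H)$ to $H(B\otimes\check C)$. The fibers of $Y\to\operatorname{Spec}R$ have dimension less than $n$, so only $0\le a<n$ occur. Thus $x_i^n$ kills $H(B\otimes\check C)$.

For a regular ring of characteristic $p$ and a proper surjection $Y\to\operatorname{Spec}R$, the map $R\to R\Gamma(Y,\mathcal O_Y)$ splits in the derived category \cite{Bha}. By Lemma \ref{lem:basic}(1), $H(B)$ is a summand of $H(B\otimes\check C)$. So $x_i^n$ kills the class of $\id$.

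(2) The map $S\to S'$ is injective. So $R'$ is defined by equations $x_i=c_ix_1$, with $c_2,\dots,c_n$ algebraically independent over $\Bbbk$. These equations span a generic $(n-1)$-dimensional space of linear combinations of the $x_i$. By (M3), $e(\fa R')=e_1(\fa|I)$ and $e(\fb R')=e_1(\fb|I)$.

The normalization $\widetilde R$ of $R'$ is a finite product of discrete valuation rings with residue field $\mathbb K$. Let $v$ range over their valuations, so that $e(\fa R')=\sum_vv(\fa)$, and likewise for $\fb$. An element $f\in\ann(P^{[s\delta]}\otimes R')$ kills the homology over each factor of $\widetilde R$. By the first paragraph, $v(f)\ge s\delta(v(\fa)-v(\fb))$. Therefore
\[
\ell(R'\cdot\id)\ge s\delta\big(e_1(\fa|I)-e_1(\fb|I)\big)-\ell(\widetilde R/R').
\]
Now apply Lemma \ref{lem:position}.
\end{proof}

\subsection{Rank bounds}

We first show that the scale stays within a polynomial range.

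\begin{lemma}\label{lem:range}
If $R'$ is a slice of dimension $j\ge2$, then for large $\delta$,
\[
\frac{\delta}{16pj}\le g(R')\le\frac{N^{2/j}n\delta}{2}.
\]
\end{lemma}

\begin{proof}
For the upper bound, apply Lemma \ref{lem:basic}(2) to $B\otimes R'$, with $a_i=x_i^{n\delta}$ and $\lambda=0$. This is allowed by Lemma \ref{lem:ann}(1), and $\ell(R'/\underline a)=d(n\delta)^j$.

For the lower bound, choose a power $q$ of $p$ with $\delta/(4pj)<q\le\delta/(4j)$. Let $R''$ be the generic one-dimensional slice of $R'$. Apply Lemma \ref{lem:tail} to $B\otimes R'$, regarded as a complex over $S'$. Together with Lemma \ref{lem:ann}(2), this gives
\[
\frac{4^jh(B\otimes R')}{q^{j-1}}\ge\ell\big(x_1^{q(j-1)}R''\cdot\id\big)\ge\frac{d\delta}2-dq(j-1)-O(1)\ge\frac{d\delta}8\ge dq.
\]
Hence $g(R')\ge q/4$.
\end{proof}

Slices are usually singular, and Lech's inequality on a singular ring involves the multiplicity of the ring. We need a version without that factor. See \cite{HMQS} for related results, and \cite[Section 6]{HH} for the discriminant argument.

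\begin{lemma}\label{lem:lech}
Let $R'$ be a slice of dimension $j$. Uniformly for all proper ideals $\fq$ containing $x_1^{n\delta},\dots,x_j^{n\delta}$,
\[
e(\fq)\le j!\,\ell(R'/\fq)+O(\delta^{j-1}).
\]
\end{lemma}

\begin{proof}
Let $Q$ be a power of $p$. By generic separability, $F=S'^{1/Q}\otimes_{S'}R'$ is a subring of $R'^{1/Q}$ with the same total ring of fractions. Elements of $R'^{1/Q}$ have traces in the normal ring $S'^{1/Q}$, so $\Delta R'^{1/Q}\subseteq F$. Moreover, $F$ is free of rank $Q^j$ over $R'$, and $R'^{1/Q}$ is free of rank $dQ^j$ over $S'$. As the residue field is perfect,
\[
\ell(R'/\fq^Q)\le\ell(R'/\fq^{[Q]})=\ell(R'^{1/Q}/\fq R'^{1/Q})\le Q^j\ell(R'/\fq)+dQ^j\ell\big(S'/(\Delta,x_1^{n\delta},\dots,x_j^{n\delta})\big).
\]
The last length is $O(\delta^{j-1})$ because $\Delta\ne0$ in $S'$. Multiply by $j!/Q^j$ and let $Q\to\infty$.
\end{proof}

We can now prove the growth estimate described in the introduction.

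\begin{lemma}\label{lem:growth}
Let $A\ge2$ be an integer with $2^A\ge n$. Let $R'$ be a slice of dimension $m=Aj$, and let $R''$ be its generic $j$-dimensional slice. Suppose that $k$ is a power of $p$ with $N^{2k}\le2^j$. Then for large $\delta$,
\[
g(R')\ge\frac{k}{384\,pA}\,g(R'').
\]
\end{lemma}

\begin{proof}
Write $B'=B\otimes R'$, $B''=B\otimes R''$ and $r=m-j$. By Lemma \ref{lem:range}, $g(R')$ is at least a positive constant times $\delta$. Choose a power $q$ of $p$ with
\[
32g(R')\le q<32p\,g(R'),
\]
and let $J$ be the corresponding resolution of $\fz^r$. It involves only $x_1,\dots,x_j$, so it is defined over $S'$ as well as over $S''$.

\emph{Step 1: an ideal of small multiplicity.} Composing the augmentation of $J$ with the unit of $B''$ gives a chain map $\varphi\colon J\to B''$. It is a cycle of $J^*\otimes B''$ and lies in $\fz^r(J^*\otimes B'')$. Let $\fq\subseteq R''$ be the annihilator of its homology class.

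Apply Lemma \ref{lem:tail} to $X=J^*\otimes B'$, which has $h(X)\le4^md\,g(R')^m$. The image in that lemma is an $R''$-module that contains the class of $\varphi$. Since $2^m\ge n^j\ge j!$, we get
\[
\ell(R''/\fq)\le\frac{16^md\,g(R')^m}{q^r}\le\frac{dq^j}{2^m}\le\frac{dq^j}{j!}.
\]
The ideal $\fq$ contains each $x_i^{n\delta}$. If it is proper, Lemma \ref{lem:lech} therefore gives $e(\fq)\le2dq^j$ for large $\delta$.

\emph{Step 2: this ideal acts with small image.} Let $Y=B''\otimes G$, where $G$ is any periodic complex over $R''$. The augmentation $J\otimes Y\to Y$ is the composite of $\varphi\otimes1$ with the action $B''\otimes Y\to Y$. So it becomes null-homotopic after multiplication by any $a\in\fq$. In particular, $a$ kills the image of $H(\fz^rY)\to H(Y)$. The cokernel of this map embeds in $H(Y/\fz^rY)$. Therefore
\begin{equation}\label{eq:small}
\ell(aH(Y))\le\lambda\rank Y,\qquad\text{where}\quad\lambda=\ell(R''/\fz^rR'')=dq^j\binom{m-1}{j}\le dq^j(3A)^j.
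\end{equation}

\emph{Step 3: comparison with the Tate inequality.} If $\fq$ is proper, let $a_1,\dots,a_j$ generate a reduction of it. Since $R''$ is Cohen--Macaulay, $\ell(R''/\underline a)=e(\fq)$. By \eqref{eq:small} and Lemma \ref{lem:basic}(2),
\[
h(B''^{\otimes k})\le N^{2k}\big(j\lambda+dq^j\big)\le d\,(12Aq)^j.
\]
If $\fq=R''$, the same bound follows from \eqref{eq:small} with $a=1$. On the other hand, Proposition \ref{prop:tate} gives $h(B''^{\otimes k})\ge k^jd\,g(R'')^j$. Hence $k\,g(R'')\le12Aq\le384\,pA\,g(R')$.
\end{proof}

\begin{theorem}\label{thm:periodic}
The absolute constant $C$ in the definition of $\Theta$ can be chosen so that the following holds. Let $R$ be a regular local ring of characteristic $p>0$ and dimension $n\ge3$. If $P$ is a periodic complex over $R$ with $0<h(P)<\infty$, then
\[
\log_2\rank P\ge4\,\Theta(n)/p^2.
\]
\end{theorem}

\begin{proof}
Complete $R$, extend its residue field to an algebraic closure, and remove the contractible summands of $P$. This puts us in the setting above without increasing the rank. We have $N\ge2$. By enlarging $C$, we may therefore assume that $p\le n$ and that $n$ exceeds any given absolute constant. Put
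\[
A=\lceil\log_2n\rceil,\qquad L=\Big\lceil\sqrt{\log n/\log\log n}\,\Big\rceil,\qquad j_0=\Big\lfloor\frac n{2A^L}\Big\rfloor\ge2.
\]
Take successive generic slices
\[
R\to R_L\to R_{L-1}\to\dots\to R_0,\qquad\dim R_i=A^ij_0.
\]
Let $\kappa=384\,pA\,(16n^3)^{1/L}$, and let $k$ be the power of $p$ with $\kappa<k\le p\kappa$.

Suppose that $N^{2k}\le2^{j_0}$, and take $\delta$ large. Lemma \ref{lem:range} gives $g(R_L)\le n\delta$ and $g(R_0)\ge\delta/(16n^2)$. So
\[
g(R_L)/g(R_0)\le16n^3.
\]
But Lemma \ref{lem:growth} gives $g(R_{i+1})/g(R_i)>(16n^3)^{1/L}$ for each $i<L$. This is a contradiction. Therefore
\[
\log_2N>\frac{j_0}{2k}\ge\frac{j_0}{768\,p^2A\,(16n^3)^{1/L}}=\frac n{p^2}\exp\!\Big(-(4+o(1))\sqrt{\log n\,\log\log n}\,\Big),
\]
where the term $o(1)$ depends only on $n$.
\end{proof}

\section{Examples and Applications}\label{sec:apps}

\subsection{Limits on Betti deficiency}

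\begin{proof}[Proof of Theorem \ref{thm:dm}]
Placing $D$ in both parities gives a periodic complex of rank $2\rank D$, with homology $H(D)^2$. A free differential module of rank $1$ over a domain has zero differential, so $\rank D\ge2$. Thus $2\rank D\le(\rank D)^2$, and Theorem \ref{thm:periodic} applies.
\end{proof}

The total Betti number $\beta(D)$ of a graded differential module is the rank of its minimal free resolution \cite{BE}. It is at most $\beta(H(D))$, and in \cite{BV} the module $D$ is called Betti-deficient when the inequality is strict. The deficiency is now limited, uniformly in the homology and in the degree of the differential.

\begin{corollary}
Let $D$ be a finitely generated graded differential module, of any degree, over a polynomial ring over a field of characteristic $p>0$. If $H(D)$ is nonzero of codimension $c\ge3$, then $\beta(D)\ge2^{\Theta(c)/p^2}$.
\end{corollary}

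\begin{proof}
Localize the minimal free resolution at a minimal prime of $H(D)$ of height $c$, and apply Theorem \ref{thm:dm}.
\end{proof}

\begin{remark}
For a bounded free complex, \eqref{eq:flag} is available. Proposition \ref{prop:tate} then gives the stronger bound $p^{n/(p-1)}$ at once, by the argument that \cite{Van} uses for $p=2$. Example \ref{ex:two} shows that this bound does not extend to arbitrary differential modules.
\end{remark}

\subsection{Matrix factorizations and vector bundles}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
The endomorphism complex $P$ of $(\phi,\psi)$ is a periodic complex of rank $4s^2$. Its differential has entries in $\fm$, so the identity is not a boundary and $H(P)\ne0$. The factorization is contractible at primes that do not contain $f$, and at primes where $R/f$ is regular \cite{Eis}. Thus every minimal prime of $H(P)$ has height at least $c$.

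Localize at such a prime. Then reduce modulo part of a regular system of parameters until the dimension is $c$. The homology remains nonzero of finite length, so Theorem \ref{thm:periodic} gives $\log_2(4s^2)\ge4\Theta(c)/p^2$. If $s=1$, then $R/f$ is singular along $\phi=\psi=0$, contrary to $c\ge3$. Hence $s\ge2$, and $4s^2\le s^4$.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:mf}, every nonfree maximal Cohen--Macaulay $R/f$-module has rank at least $2^{\Theta(c)/p^2}/e(R/f)$.

In particular, let $X\subset\mathbb P^{n-1}$ be a smooth hypersurface in characteristic $p$, with $n\ge3$. A vector bundle on $X$ with no intermediate cohomology in any twist, and of rank less than $2^{\Theta(n)/p^2}/\deg X$, is a direct sum of line bundles $\mathcal O_X(a)$.
\end{corollary}

\begin{proof}
Since $c\ge3$, the ring $R/f$ is a normal domain. Remove the free summands of the module. What remains is the cokernel $M$ of a reduced matrix factorization, whose size is the minimal number of generators of $M$ \cite{Eis}. This number is at most $e(M)=e(R/f)\rank M$. For the second statement, apply the first to the module of twisted global sections, localized at the vertex of the cone over $X$.
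\end{proof}

\subsection{Beyond nearly exponential bounds}

The term $o(1)$ has two sources. Each step of the tower divides the dimension by about $\log n$, in order to absorb the factorial in Lemma \ref{lem:lech}. The tower also needs many steps, because Lemma \ref{lem:range} confines the scale only up to a polynomial factor. Removing both losses would answer the following question, which we leave open.

\begin{question}
For each prime $p$, is there a constant $a_p>1$ such that every differential module as in Theorem \ref{thm:dm} has rank at least $a_p^n$? Can one take $a_2=\sqrt2$, as Example \ref{ex:two} suggests?
\end{question}

\begin{thebibliography}{HMQS20}

\bibitem[ABI07]{ABI} L.~L. Avramov, R.-O. Buchweitz and S. Iyengar, \emph{Class and rank of differential modules}, Invent. Math. \textbf{169} (2007).

\bibitem[BV23]{BV} M. Banks and K. VandeBogert, \emph{Differential modules and deformations of free complexes}, arXiv:2308.01973.

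\bibitem[Bha12]{Bha} B. Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012).

\bibitem[BDPP13]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[BE21]{BE} M.~K. Brown and D. Erman, \emph{Minimal free resolutions of differential modules}, arXiv:2103.08471.

\bibitem[BW24]{BW} M.~K. Brown and M.~E. Walker, \emph{Ranks of matrix factorizations and sheaf cohomology}, arXiv:2412.01060.

\bibitem[BGS87]{BGS} R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer, \emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math. \textbf{88} (1987).

\bibitem[Eis80]{Eis} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

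\bibitem[Erm21]{Erm} D. Erman, \emph{Matrix factorizations of generic polynomials}, arXiv:2112.08864.

\bibitem[Gre89]{Gre} M. Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. \textbf{1389}, Springer, 1989.

\bibitem[HH90]{HH} M. Hochster and C. Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[HMQS20]{HMQS} C. Huneke, L. Ma, P.~H. Quy and I. Smirnov, \emph{Asymptotic Lech's inequality}, Adv. Math. \textbf{372} (2020).

\bibitem[HS06]{HS} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem[IW18]{IW} S.~B. Iyengar and M.~E. Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. \textbf{221} (2018).

\bibitem[Kn\"o87]{Kno} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987).

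\bibitem[KU26]{Kth} \emph{A K-theory obstruction to ranks of Ulrich bundles}, arXiv:2612.10140.

\bibitem[Lec60]{Lec} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. \textbf{4} (1960).

\bibitem[LS81]{LS} J. Lipman and A. Sathaye, \emph{Jacobian ideals and a theorem of Brian\c con--Skoda}, Michigan Math. J. \textbf{28} (1981).

\bibitem[LRT26]{LRT} A.~F. Lopez, D. Raychaudhury and Y. Takahashi, \emph{A linear lower bound on the Ulrich complexity of hypersurfaces}, arXiv:2607.03944.

\bibitem[NR09]{NR} U. Nagel and V. Reiner, \emph{Betti numbers of monomial ideals and shifted skew shapes}, Electron. J. Combin. \textbf{16} (2009).

\bibitem[NS18]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem[Pol11]{Pol} A. Polishchuk, \emph{Lefschetz type formulas for dg-categories}, arXiv:1111.0728.

\bibitem[Tri15]{Tri} A. Tripathi, \emph{Rank 3 arithmetically Cohen--Macaulay bundles on hypersurfaces}, arXiv:1506.03165.

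\bibitem[Van26]{Van} K. VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\bibitem[Wal17]{Wal} M.~E. Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. \textbf{186} (2017).

\end{thebibliography}

\end{document}
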